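# Limits of recursive garbling for key agreement and oblivious transfer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Black-box separations leave open whether the code of a one-way function can be used to build key agreement. Two standard ways to use this code are to garble it and to prove statements about it in zero knowledge. Existing separations cover these techniques only for protocols with perfect agreement or a constant number of rounds, and only for circuits that do not themselves garble or prove. We remove these restrictions. We give an oracle relative to which one-way functions exist, all oracle circuits can be garbled and have witness-indistinguishable proofs, and no key agreement protocol is secure. Relative to a second oracle, public-key encryption also exists, but oblivious transfer does not. Both results follow from one theorem: polynomially many queries make the outputs of the two parties nearly conditionally independent. Its proof has each garbled circuit evaluated once by its creator, in increasing order of length.

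## 1. Introduction

A central question in cryptography is whether one-way functions imply key agreement. Impagliazzo and Rudich (1989) rule out black-box constructions by attacking every protocol in the random oracle model, and Barak and Mahmoody (2009) find the optimal attack. Gertner et al. (2000) similarly separate oblivious transfer from public-key encryption.

These results do not apply to constructions that use a circuit for the underlying primitive. Garbled circuits (Yao, 1986) and zero-knowledge proofs (Goldreich et al., 1991) use such circuits, and both require only one-way functions. They can bypass black-box barriers. The oblivious transfer extension of Beaver (1996) has a round complexity that black-box constructions cannot attain (Garg et al., 2018b), and Döttling and Garg (2017) use garbling to obtain identity-based encryption from the Diffie–Hellman assumption.

To capture these techniques, one can supply proofs or garbling for circuits with oracle gates. Brakerski et al. (2011) rule out key agreement from one-way functions and zero-knowledge proofs in this way. Asharov and Segev (2015) do so for private-key functional encryption. Both results require the parties to agree with probability one. Garg et al. (2017) introduce the more permissive *monolithic* model, in which a circuit given to a primitive may also call that primitive.

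We prove two separations in the monolithic setting. Even with garbling and zero-knowledge proofs for all oracle circuits,

(a) one-way functions and collision-resistant hashing do not yield key agreement;

(b) public-key encryption does not yield semi-honest oblivious transfer.

Both statements allow any polynomial number of rounds, imperfect correctness, and any depth of nesting.

The closest earlier work is Garg et al. (2018a), who rule out public-key encryption from garbling of circuits with one-way function gates. Following Canetti et al. (2015), they compile the evaluation oracle out of the construction. Each compilation step increases the cost polynomially, so the method reaches a constant number of rounds. It leaves open both general key agreement and circuits with garbling or evaluation gates, and (a) settles both. We borrow from them an oracle that opens a garbled circuit given two encoded inputs. We use it to ensure that a party needs to evaluate each of its garbled circuits for others at most once. The parties' query cost then grows by a constant factor over the entire protocol.

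Section 2 gives the notation and definitions. Section 3 constructs the oracles. Section 4 presents the attack and the decoupling theorem, and Section 5 derives the two separations. Section 6 discusses their scope. All proofs are in the supplementary material.

## 2. Notation and definitions for circuits with oracle gates

An *oracle gate* reads a query from its input wires and writes the answer, truncated or padded, on its output wires. The length of a query is at least one and at least the total length of its arguments. For a gate, it is at most the number of input wires. Write $C^O(x)$ for the output of circuit $C$ with oracle $O$. An *efficient* algorithm is a uniform probabilistic polynomial-time oracle algorithm, and $\kappa$ is the security parameter.

A *garbling scheme* maps a circuit $C$ with $k$ inputs to a string $T$ and a label table $\Lambda=(\Lambda_{i,0},\Lambda_{i,1})_{i\le k}$. Write $\Lambda[x]=(\Lambda_{i,x_i})_{i\le k}$. Evaluating $(T,\Lambda[x])$ gives $C^O(x)$. For adversarially chosen $(C,x)$, this pair must be indistinguishable from one simulated from $\kappa$, $|C|$, $k$ and $C^O(x)$. This is projective garbling with simulation privacy (Bellare et al., 2012).

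A non-interactive *witness-indistinguishable proof* shows that $C^O(w)=1$ for some $w$, and hides which of two witnesses was used.

We require both primitives for all circuits with $O$-gates. The following examples show what this permits.

**Example 1 (Garbling a generator).** A party garbles a pseudorandom generator built from the one-way function, as in Beaver (1996).

**Example 2 (Certified garbling).** A party proves that it garbled a circuit correctly. The statement contains garbling gates.

**Example 3 (Nested evaluation).** A garbled circuit evaluates a garbled circuit from the other party, verifies a proof about the result, and outputs a new garbled circuit.

In *key agreement*, Alice and Bob output the same bit with probability tending to one, and every efficient eavesdropper predicts Bob's bit with probability at most $1/2+o(1)$. In *oblivious transfer*, Alice has uniform bits $(x_0,x_1)$, Bob has a uniform bit $c$, and Bob outputs $x_c$ with probability tending to one. After an honest execution, neither can Alice efficiently predict $c$, nor Bob $x_{1-c}$, with probability above $1/2+o(1)$. The usual definitions imply these weaker ones.

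A protocol has *cost $n$* if it has at most $n$ messages and each party's queries have total length at most $n$, whatever messages and answers the party receives. The parties have independent finite strings of coins, which include their inputs. By appending empty messages, we may assume that each party fixes its output, $Y_A$ or $Y_B$, when it sends its last message.

## 3. The oracles and their primitives

For each nonempty string $d$, draw $H(d)$ independently and uniformly from $\{0,1\}^{3|d|}$. The *source* of a string $T$ is its lexicographically first preimage, if one exists.

A *descriptor* is a string $d$ that starts with $1$ and encodes, with optional padding, a tuple $(r,h,C,w,\Lambda)$:

- $r$ is a nonce;
- $C$ is an oracle circuit with $|w|+k$ inputs, and $w$ is a hidden input;
- $\Lambda$ has $k\ge0$ pairs of labels, with $\Lambda_{i,0}\ne\Lambda_{i,1}$;
- the header $h$ is either $(\mathsf{circuit},C)$, or $(\mathsf{address},z)$ for a possibly empty string $z$.

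We require the oracle gates of $C$ to have at most $|d|/3$ input wires in total. A tuple $L$ *fits* $d$ if $d$ is a descriptor and $L=\Lambda[x]$ for some $x$. A descriptor with $k=0$ is *label-free*, and only the empty tuple $\varnothing$ fits it.

The oracle $O$ answers queries to $H$, to a fixed PSPACE-complete language, and of the following two types.

- $\mathsf{Ev}(T,L)$ returns $(h,C^O(w,x))$ if $L=\Lambda[x]$ fits the source of $T$.
- $\mathsf{Rev}(T,L,L')$ returns the source of $T$ if $L\ne L'$ and both fit it.

The oracle $O^+$, whose circuits have $O^+$-gates, has one more type.

- $\mathsf{Dec}(s,T)$ returns the source $d$ of $T$ if $s$ and $d$ are label-free descriptors and $d$ has header $(\mathsf{address},H(s))$.

In all other cases these queries return $\bot$. Every gate query within $\mathsf{Ev}(T,L)$ is shorter than $T$, so both oracles are well defined by induction on length. As in Gertner et al. (2000) and Mahmoody et al. (2014), the encryption scheme provided by $O^+$ has publicly testable keys and ciphertexts.

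The function $H$ is injective with probability at least $1-\sum_{\ell\ge1}2^{-\ell-1}=1/2$.

**Theorem 1 (Existence of the primitives).** *For almost every injective $H$, the following exist relative to each of $O$ and $O^+$:*

*(a) an injective one-way function and a collision-resistant hash family;*

*(b) a perfectly correct garbling scheme for all oracle circuits;*

*(c) perfectly complete and perfectly sound non-interactive witness-indistinguishable proofs for all oracle circuits.*

*Relative to $O^+$, there is also a perfectly correct, semantically secure public-key encryption scheme.*

Parts (a) and (c) give non-interactive zero-knowledge proofs with a common random string, because the constructions of Håstad et al. (1999) and Feige et al. (1999) relativize. The circuits in (b) and (c) may run the algorithms of all these schemes, so Examples 1–3 are covered.

## 4. From an assisted execution to conditional independence

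### 4.1 The assisted execution

We first describe an imaginary execution that uses only $H$ and the PSPACE language. In it, Alice and Bob assist a third participant, Eve, by making public announcements. A real attacker will obtain these announcements from the oracle.

Let $\Gamma_A,\Gamma_B,\Gamma_E$ be the sets of inputs to $H$ that the participants have *read*, stored with their values. The table $\Gamma_E$ is public and initially contains all inputs of length at most $m$. An input in $\Gamma_P\setminus\Gamma_E$ is *private* to party $P$. The state is *clean* if no input is private to both parties.

**Local simulation.** Party $P$ answers its own queries as follows. It answers $H$-queries by reading $H$, and PSPACE queries directly. For $\mathsf{Dec}(s,T)$, it first reads $s$. For an $\mathsf{Ev}$, $\mathsf{Rev}$ or $\mathsf{Dec}$ query about $T$, it *looks up* $T$ in $\Gamma_P\cup\Gamma_E$.

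- If $T$ has a preimage there, $P$ takes the first one as the source and follows the definition of the query. It answers any gates by local simulation.
- Otherwise the query is *foreign*. If it is an $\mathsf{Ev}$ query whose answer has been announced, $P$ uses that answer. If not, $P$ uses $\bot$.

**Eve's rule.** Eve keeps a public list of *registered* pairs $(T,L)$, each with an owner. Let $\mathcal K_P$ be the set of unregistered pairs $(T,L)$ such that $T$ has no preimage in $\Gamma_E$, $T$ has a preimage in $\Gamma_P$, and $L$ fits the first such preimage.

Eve's view $v$ is the ordered record of all public events. Let $\mu$ be the law of the parties' coins and tables, conditional on $v$ and on the current state being clean.

Before the first message and after every message, Eve repeatedly performs the first applicable step below, until none applies. She updates $\mu$ after each step and breaks ties in a fixed order.

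1. **Read.** If $\mu(d\in\Gamma_A\cup\Gamma_B)\ge\eta_1$ for some $d\notin\Gamma_E$, Eve reads $d$.

2. **Probe.** If $\mu\{(T,L)\in\mathcal K_Q\}\ge\eta_2$ for some pair and party $Q$, then $Q$ announces whether $(T,L)\in\mathcal K_Q$. Suppose that it is. If no pair with this $T$ is registered, Eve registers $(T,L)$ with owner $Q$. Otherwise $Q$ *opens* $T$: it announces its first preimage of $T$, and Eve reads that input.

3. **Decrypt** (for $O^+$ only). Suppose that $(T,\varnothing)$ is registered to $Q$, its announced answer has header $(\mathsf{address},z)$, and $T$ has no preimage in $\Gamma_E$. If $z=H(s)$ for a label-free descriptor $s\in\Gamma_E$, or if $(z,\varnothing)$ is registered to the other party, then $Q$ opens $T$.

4. **Evaluate.** Among registered pairs $(T,L)$ with no announced answer and no preimage of $T$ in $\Gamma_E$, choose one with the shortest $T$. Its owner computes $\mathsf{Ev}(T,L)$ by local simulation and announces the answer.

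The execution aborts if $\mu$ is undefined, or if Step $j$ would be performed more than $M_j$ times ($j=1,2$). Section S3 specifies $m,\eta_1,\eta_2,M_1,M_2$. A *turn* is the computation of a protocol message or of an answer in Step 4.

### 4.2 Decoupling

**Theorem 2 (Decoupling).** *Fix a protocol of cost $n$ and $0<\varepsilon<1$. Probabilities are over $H$ and the coins.*

*(a) If the protocol uses $O$, an eavesdropper can compute a string $V$ from the transcript with $O(n^8/\varepsilon^6)$ queries of polynomial length, such that*
$$d_{\rm TV}\{(V,Y_A,Y_B),\ (V,Y_A^*,Y_B^*)\}\le\varepsilon. \tag{1}$$
*Here $Y_A^*$ and $Y_B^*$ are independent given $V$, with laws $\nu_A(\cdot\mid V)$ and $\nu_B(\cdot\mid V)$ that can be computed from $V$.*

*(b) If the protocol uses $O^+$, Alice and Bob can compute strings $V$ and $V'$ from their respective views, with the same query bound, such that (1) holds and $\Pr(V\ne V')\le\varepsilon$.*

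*Both statements also hold conditionally on the values of $H$ on all inputs of length at most $\ell$, for any $\ell\le\log_2n$. For an efficient protocol and fixed $\varepsilon$, these algorithms are efficient, and the laws $\nu_A,\nu_B$ can be efficiently evaluated and sampled with negligible error.*

Three features of Eve's rule drive the proof.

First, each $T$ is evaluated at most once in Step 4, because a second fitting input opens it. That evaluation costs at most half the length of its descriptor. The parties' total cost $S$ therefore satisfies $S\le 7n/3+S/2$, however many queries Eve makes.

Second, Eve learns that a pair fits before she requests its evaluation. An evaluation may call the other party's garbled circuits, but only shorter ones. By the time it starts, the likely shorter calls have been answered.

Third, a real attacker does not see who owns a garbled circuit. We take $\eta_1$ much smaller than $\eta_2$. Then, if one party is likely enough to hold $T$ to trigger a probe, the other party is very unlikely to hold it.

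## 5. Applications to two separation problems

### 5.1 Key agreement

**Corollary 1.** *For every protocol of cost $n$ relative to $O$, an eavesdropper with $O(n^8/\varepsilon^6)$ queries can output $Y_E$ such that*
$$\Pr(Y_E=Y_B)\ge\Pr(Y_A=Y_B)-2\varepsilon.$$

Thus the eavesdropper predicts Bob's output essentially as well as Alice does, whatever their agreement probability.

### 5.2 Oblivious transfer

**Corollary 2.** *Consider a protocol of cost $n$ relative to $O^+$ with uniform inputs $(x_0,x_1)$ and $c$, in which Bob's output differs from $x_c$ with probability $\gamma$. With $O(n^8/\varepsilon^6)$ further queries, Alice can predict $c$ with probability $1/2+\Delta_A$ and Bob can predict $x_{1-c}$ with probability $1/2+\Delta_B$, where*
$$2\Delta_A+\Delta_B\ge 1/2-\gamma-5\varepsilon.$$

### 5.3 Fixed oracles

The corollaries average over $H$. The next theorem fixes it.

**Theorem 3 (Separations).** *For almost every injective $H$, the primitives of Theorem 1 exist, and*

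*(a) there is no key agreement protocol relative to $O$;*

*(b) there is no oblivious transfer protocol relative to $O^+$.*

Fully black-box constructions relativize (Reingold et al., 2004). Theorem 3 therefore excludes them even when they may garble, and prove statements about, arbitrary oracle circuits.

## 6. Discussion

The separations of Impagliazzo and Rudich (1989) and Gertner et al. (2000) survive unrestricted combinations of garbling and zero-knowledge proofs. A construction that overcomes either must use more than the stated guarantees of these tools.

Our results are oracle separations for uniform classical adversaries. They do not cover succinct arguments or reusable garbling for oracle circuits. Reusability in particular would invalidate the bound of one evaluation per descriptor. We have not optimized the exponent in Theorem 2, and we do not know whether a quadratic attack exists in this model.

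## References

Asharov, G. and Segev, G. (2015). Limits on the power of indistinguishability obfuscation and functional encryption. *FOCS*.

Barak, B. and Mahmoody, M. (2009). Merkle puzzles are optimal. *CRYPTO*.

Beaver, D. (1996). Correlated pseudorandomness and the complexity of private computations. *STOC*.

Bellare, M., Hoang, V. T. and Rogaway, P. (2012). Foundations of garbled circuits. *CCS*.

Brakerski, Z., Katz, J., Segev, G. and Yerukhimovich, A. (2011). Limits on the power of zero-knowledge proofs in cryptographic constructions. *TCC*.

Canetti, R., Kalai, Y. T. and Paneth, O. (2015). On obfuscation with random oracles. *TCC*.

Döttling, N. and Garg, S. (2017). Identity-based encryption from the Diffie–Hellman assumption. *CRYPTO*.

Feige, U., Lapidot, D. and Shamir, A. (1999). Multiple noninteractive zero knowledge proofs under general assumptions. *SIAM J. Comput.* 29.

Garg, S., Hajiabadi, M., Mahmoody, M. and Mohammed, A. (2018a). Limits on the power of garbling techniques for public-key encryption. *CRYPTO*.

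Garg, S., Mahmoody, M., Masny, D. and Meckler, I. (2018b). On the round complexity of OT extension. *CRYPTO*.

Garg, S., Mahmoody, M. and Mohammed, A. (2017). Lower bounds on obfuscation from all-or-nothing encryption primitives. *CRYPTO*.

Gertner, Y., Kannan, S., Malkin, T., Reingold, O. and Viswanathan, M. (2000). The relationship between public key encryption and oblivious transfer. *FOCS*.

Goldreich, O., Micali, S. and Wigderson, A. (1991). Proofs that yield nothing but their validity. *J. ACM* 38.

Håstad, J., Impagliazzo, R., Levin, L. and Luby, M. (1999). A pseudorandom generator from any one-way function. *SIAM J. Comput.* 28.

Impagliazzo, R. and Rudich, S. (1989). Limits on the provable consequences of one-way permutations. *STOC*.

Mahmoody, M., Maji, H. and Prabhakaran, M. (2014). On the power of public-key encryption in secure computation. *TCC*.

Reingold, O., Trevisan, L. and Vadhan, S. (2004). Notions of reducibility between cryptographic primitives. *TCC*.

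Yao, A. (1986). How to generate and exchange secrets. *FOCS*.

---

# Supplementary Material

Section S1 gives three lemmas. Section S2 proves Theorem 1, Section S3 proves Theorem 2, and Section S4 proves the results of Section 5. Throughout, $N=6n$.

## S1. Preliminaries

Consider a procedure that accesses $H$ only by reading it. An *accident* occurs if a string has an unread preimage when it is looked up, or if two distinct read inputs longer than $m$ have the same value.

**Lemma S1.** *Suppose that the procedure first reads all inputs of length at most $m$, and then makes at most $J$ reads and $J$ look-ups. An accident has probability at most $2J^24^{-m}$.*

*Proof.* Given the past, the unread values are independent and uniform. A string of length $3\ell$ with $\ell>m$ has an unread preimage with probability at most $2^\ell2^{-3\ell}\le4^{-m}$, and other strings have none. A new value repeats an earlier one with probability at most $J8^{-m}$. Apply the union bound. ∎

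**Lemma S2.** *For every $H$ and all coins, the assisted execution has at most $N$ turns. The protocol queries and gate queries that the parties process have total length at most $N$.*

*Proof.* We first show by induction on $|d|$ that locally evaluating a descriptor $d$ triggers queries of total length at most $|d|/2$, counting all depths. Its own gates have total query length at most $|d|/3$. A gate query of length $\ell$ can evaluate only a descriptor of length at most $\ell/3$, and so triggers further length at most $\ell/6$. The total is at most $7|d|/18\le|d|/2$.

Let $S$ be the total length processed up to any given time. Protocol turns contribute at most $2(n+n/6)=7n/3$. Step 4 evaluates each $T$ at most once, so its descriptors are distinct members of $\Gamma_A\cup\Gamma_B$. Their lengths sum to at most $S$. Hence $S\le7n/3+S/2$, which gives $S\le5n$. There are at most $n+S\le N$ turns. ∎

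In particular, $|\Gamma_A\cup\Gamma_B|\le N$. The next lemma is a version of the independence lemma of Barak and Mahmoody (2009), whose learning rule is Step 1. Let $\mu_A,\mu_B$ be the marginals of $\mu$. For states $a$ of Alice and $b$ of Bob, write $a\sim b$ if they share no private input.

**Lemma S3.** *Suppose that Step 1 does not apply and $\delta=N\eta_1\le1/10$. Then $\mu_B\{b:b\not\sim a\}\le\delta$ for each $a$ in the support of $\mu_A$, and symmetrically. For $a\sim b$,*
$$(1-2\delta)\mu_A(a)\mu_B(b)\le\mu(a,b)\le2\mu_A(a)\mu_B(b). \tag{S1}$$
*Consequently, $d_{\rm TV}(\mu,\mu_A\otimes\mu_B)\le3\delta$.*

*Proof.* The first claim is a union bound over the private inputs of $a$.

Call $a$ consistent with $v$ if its table agrees with $\Gamma_E$, and replaying Alice against $v$ reads exactly that table and reproduces her messages and announcements. This condition does not involve $b$. Put
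$$\alpha(a)=\mathbf 1(a\text{ is consistent})\ \Pr(\text{coins of }a)\prod_{d\in\Gamma_A\setminus\Gamma_E}2^{-3|d|},$$
and define $\beta(b)$ likewise. Eve's actions depend only on her view. In a clean state, the two private tables and $\Gamma_E$ constrain disjoint sets of values of $H$. Therefore
$$\mu(a,b)\propto\alpha(a)\beta(b)\mathbf 1(a\sim b). \tag{S2}$$

On the supports of the marginals, we can thus write $\mu(a,b)=f(a)g(b)\mu_A(a)\mu_B(b)\mathbf 1(a\sim b)$ with $f,g>0$. Let $\bar f$ and $\bar g$ be their means under $\mu_A$ and $\mu_B$. Summing over one coordinate gives
$$f(a)\sum_{b\sim a}g(b)\mu_B(b)=1,\qquad g(b)\sum_{a\sim b}f(a)\mu_A(a)=1. \tag{S3}$$
Hence $f\ge1/\bar g$ and $g\ge1/\bar f$. Substituting these bounds in (S3) and using the first claim gives $f\le\bar f/(1-\delta)$ and $g\le\bar g/(1-\delta)$.

Let $\lambda=(1-\delta)/(1-2\delta)\le9/8$. Then
$$\sum_{b\sim a}g(b)\mu_B(b)\ge\bar g-\frac{\delta\bar g}{1-\delta}=\frac{\bar g}{\lambda}.$$
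So $f\le\lambda/\bar g$, and similarly $g\le\lambda/\bar f$. Averaging the bounds on $f$ gives $1\le\bar f\bar g\le\lambda$. It follows that $1/\lambda\le f(a)g(b)\le\lambda^2$, which implies (S1). Finally, $\sum(\mu_A\mu_B-\mu)_+\le\delta+2\delta$. ∎

## S2. Proof of Theorem 1

Fix an efficient adversary, and first average over $H$. Take $m=\lfloor\kappa/4\rfloor$. We answer queries by local simulation with a single table. By the first paragraph of the proof of Lemma S2, this takes polynomially many look-ups and reads beyond the initial table. Absent an accident, induction on query length shows that all answers are correct. By Lemma S1, accidents have probability at most $\mathrm{poly}(\kappa)2^{-\kappa/2}$.

**Part (a).** Take $x\mapsto H(0x)$ for $x\in\{0,1\}^\kappa$. The string $0x$ is not a descriptor, so look-ups of the challenge can correctly be treated as foreign. Let the adversary read $0x'$ for its final guess $x'$. Absent an accident, it succeeds only by reading $0x$. Its view is independent of $x$ until then, so this has probability at most $\mathrm{poly}(\kappa)2^{-\kappa}$.

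For hashing with key $t\in\{0,1\}^\kappa$, map $x\in\{0,1\}^{2\kappa}$ to the first $\kappa$ bits of $H(0tx)$. Polynomially many reads contain a collision with probability at most $\mathrm{poly}(\kappa)2^{-\kappa}$.

**A privacy game.** Nonces are uniform in $\{0,1\}^\kappa$. Labels are $\Lambda_{i,j}=(u_{i,j},\pi_i\oplus j)$, with independent uniform $u_{i,j}\in\{0,1\}^\kappa$ and bits $\pi_i$.

The adversary chooses a header $h$, a descriptor length, and triples $(C_j,w_j,x_j)$ for $j=0,1$. The header is a circuit header or has an empty address. Both triples must give valid descriptors with that header and length, the same $k$, and the same output $y$. Otherwise the outcome of the game is a coin flip. The challenger draws a bit $c$, forms the descriptor $d_c$, and returns $T=H(d_c)$ and $L=\Lambda[x_c]$. The adversary guesses $c$.

Compare this with a game in which $T$ and $L$ are uniform, and local simulation uses the announced answer $(h,y)$ for $\mathsf{Ev}(T,L)$. That game is independent of $c$, the nonce, and the unused strings $u_{i,j}$. Couple the two games by setting $H(d_c)=T$. They agree unless

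- an accident occurs;
- the simulation reads $d_c$; or
- a query about $T$ contains a fitting tuple other than $L$.

Indeed, in the remaining case all queries about $T$ other than $\mathsf{Ev}(T,L)$ truly return $\bot$. For $\mathsf{Dec}$, this follows from the restriction on $h$. The last two events require guessing $\kappa$ independent bits. Thus the average advantage has absolute value at most $\mathrm{poly}(\kappa)2^{-\kappa/2}$.

**Part (b).** To garble $C$, output $H(d)$ and $\Lambda$, where $d$ has circuit $C$, empty hidden input and empty address. Pad $d$ to a fixed, sufficiently large polynomial length in $\kappa+|C|$. Evaluate with $\mathsf{Ev}$. Given $y$, the simulator uses a descriptor of the same length with hidden input $y$ and a circuit that copies it, together with the labels of $0^k$. The privacy game gives security.

**Part (c).** A proof for $C$ with witness $w$ is $T=H(d)$, where $d$ is label-free with header $(\mathsf{circuit},C)$ and hidden input $w$. Accept if $\mathsf{Ev}(T,\varnothing)=((\mathsf{circuit},C),1)$. The source of any accepted proof contains a witness, so soundness is perfect. The privacy game gives witness indistinguishability.

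**Encryption.** The secret key $s$ is a label-free descriptor with a random nonce, an empty address and a circuit with no output. The public key is $z=H(s)$. To encrypt $w$, output $T=H(d)$, where $d$ is label-free with a fresh nonce, address $z$, hidden input $w$ and a circuit with no output. Decrypt with $\mathsf{Dec}(s,T)$.

For security, replace $z$ and $T$ by uniform strings as above. Their $\mathsf{Ev}$ answers do not depend on $w$. A query $\mathsf{Dec}(s',T)$ reads $s'$ and succeeds only if $H(s')=z$. Hence the simulation fails only through an accident or by reading $s$ or $d$, and the same bound holds.

**Fixing $H$.** All these schemes are perfectly correct when $H$ is injective. In a distinguishing game, let $D(H)$ be the conditional mean of $(-1)^{c\oplus\text{guess}}$. A second adversary can run an independent copy of the whole game and add that copy's error bit to its guess, modulo two. Its bias is $D(H)^2$, so $\mathbb E\{D(H)^2\}\le\mathrm{poly}(\kappa)2^{-\kappa/2}$.

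Markov's inequality and the Borel–Cantelli lemma give $|D(H)|\le2^{-\kappa/8}$ for all large $\kappa$, almost surely. For part (a), apply the same two tools directly to the success probability. There are countably many adversaries. ∎

## S3. Proof of Theorem 2

### S3.1 Parameters and bad events

Let $\theta=\varepsilon/40$, and set
$$\eta_2=\frac{\theta}{N^2},\qquad M_2=\Big\lceil\frac{2N}{\theta\eta_2}\Big\rceil,\qquad\eta_1=\frac{\theta}{NM_2},\qquad M_1=\Big\lceil\frac{N}{\theta\eta_1}\Big\rceil.$$
Then $\delta=N\eta_1=\theta/M_2$. Let $J=M_1+M_2+2N$, and let $m$ be the least integer such that
$$p_0:=2J^24^{-m}\le\theta\eta_2/M_2.$$
We have $M_2=O(N^3/\theta^2)$, $M_1=O(N^5/\theta^4)$, and $n\le2^m=O(N^{15/2}/\theta^6)$.

Run the real and assisted executions with the same $H$ and coins. Count each probed string $T$ and each announced address as a look-up, and call an input read once any participant has read it. By Lemma S2, Lemma S1 applies with this $J$.

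Define six bad events in the assisted execution.

- $B_1$: an accident occurs.
- $B_2$: the state is not clean at some time.
- $B_3$: a foreign query of one party involves a pair in the other party's set $\mathcal K$. Here $\mathsf{Ev}(T,L)$ involves $(T,L)$, $\mathsf{Rev}(T,L,L')$ involves $(T,L)$ and $(T,L')$, and $\mathsf{Dec}(s,T)$ involves $(T,\varnothing)$.
- $B_4$: Eve probes one party about $T$ while the other has a private preimage of $T$.
- $B_5$: at the start of a turn, $(z,\varnothing)\in\mathcal K_A\cup\mathcal K_B$ for an announced address $z$.
- $B_6$: the execution aborts.

### S3.2 Probability of the bad events

**Lemma S4.** $\Pr(B_1\cup\dots\cup B_6)\le13\theta$.

*Proof.* Lemma S1 gives $\Pr(B_1)\le p_0\le\theta$. For $B_3,\dots,B_6$, it suffices to count occurrences that precede any occurrence of $B_2$.

*Events $B_2$ and $B_3$.* These can first occur only during a turn. Condition on the view and on a clean state at its start, and suppose that it is Alice's turn. Neither Step 1 nor Step 2 applies.

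Run her turn using an independent random function for inputs outside $\Gamma_A\cup\Gamma_E$. We can couple this run with the actual turn so that they agree until she first reads a private input of Bob. The run depends only on her state, the view and independent randomness. By the length bounds in the proof of Lemma S2, it reads at most $N$ inputs and involves at most $2N$ pairs.

Under $\mu_B$, each input is private to Bob with probability less than $\eta_1$, and each pair is in $\mathcal K_B$ with probability less than $\eta_2$. By (S1), the turn causes $B_2$ or $B_3$ with probability at most $2(N\eta_1+2N\eta_2)$. Summing over at most $N$ turns gives at most $\theta+4\theta$.

*Event $B_4$.* Condition on the view and on a clean state at a probe, addressed to Alice, say. Step 1 does not apply. Let $\sigma$ and $\tau$ be the $\mu$-probabilities that Alice and Bob, respectively, have a private preimage of $T$. The probing rule gives $\sigma\ge\eta_2$.

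By Lemma S3, the pairs $a\sim b$ in which both have such a preimage have measure at least $\sigma(\tau-\delta)$ under $\mu_A\otimes\mu_B$. Their preimages are distinct, so an accident has occurred. The lower bound in (S1) gives
$$\tau\le\delta+\frac{2}{\eta_2}\Pr(B_1\mid v,\text{clean}).$$
Multiply by $\Pr(\text{clean}\mid v)$, average over $v$, and sum over at most $M_2$ probes. The result is at most $M_2(\delta+2p_0/\eta_2)\le3\theta$.

*Event $B_5$.* At the start of a turn, Step 2 does not apply, and the view determines at most $N$ announced addresses. The total over all turns is at most $2N^2\eta_2=2\theta$.

*Event $B_6$.* If $\mu$ is undefined, then $B_2$ has occurred almost surely. Given the view and a clean state, each performance of Step 1 makes a private input public with probability at least $\eta_1$. This can happen at most $N$ times. Therefore
$$\eta_1\sum_{j\le M_1}\Pr(\text{the $j$th performance occurs in a clean state})\le N.$$
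So Eve reaches the limit $M_1$ without $B_2$ with probability at most $N/(\eta_1M_1)\le\theta$.

Similarly, each probe is positive with conditional probability at least $\eta_2$. Each $T$ has at most two positive probes, since the second opens it. There are thus at most $2N$ positive probes, and the corresponding bound is $2N/(\eta_2M_2)\le\theta$.

The bounds sum to $(1+5+3+2+2)\theta=13\theta$. ∎

### S3.3 Agreement with the real execution

**Lemma S5.** *If no bad event occurs, every answer given by local simulation is the true oracle answer.*

*Proof.* We use induction on the order in which answers are completed. Since there is no accident, all preimages of a looked-up string have been read. Either they are short and all lie in $\Gamma_E$, or there is at most one. Thus a query that is not foreign uses the true source, and its answer is correct by induction. Announced answers are also correct by induction.

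It remains to consider a foreign query about $T$ that party $P$ answers with $\bot$. Suppose that its true answer is not $\bot$. Then the source of $T$ is private to the other party $Q$. Since $B_3$ does not occur, every pair involved in the query is registered, and its owner must be $Q$. At most one pair is registered for $T$, so the query is not of type $\mathsf{Rev}$.

The answer for the registered pair was announced before the current turn. In a protocol turn, this holds because Step 4 did not apply. In a turn that evaluates $T_0$, it holds because $|T|<|T_0|$ and Step 4 chooses the shortest string. So the query is not of type $\mathsf{Ev}$.

The query must then be $\mathsf{Dec}(s,T)$, where $s$ is label-free and $z=H(s)$ is the announced address of $T$. That announcement was a look-up of $z$, so $s$ was read before the current turn. Consider the start of the turn.

- If $s\in\Gamma_E$, then Step 3 applied, which is impossible at the start of a turn.
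- If $s$ was private to $Q$, then $B_2$ occurs, because $P$ reads $s$.
- Otherwise $s$ was private to $P$ alone and is the only preimage of $z$. Since $B_5$ does not occur, $(z,\varnothing)$ was registered, and its owner was $P$. Again Step 3 applied.

Each case is a contradiction. ∎

Thus, absent bad events, the two executions have the same transcript and outputs.

### S3.4 Computing Eve's view

For part (a), the eavesdropper processes the real transcript one message at a time and follows Eve's rule, aborting on any inconsistency. She replaces the announcements as follows.

- A probe of $(T,L)$ is positive when $\mathsf{Ev}(T,L)\ne\bot$.
- If it is positive and $(T,L_0)$ is registered, she opens $T$ by calling $\mathsf{Rev}(T,L_0,L)$.
- In Step 4, she calls $\mathsf{Ev}(T,L)$.

Suppose that no bad event occurs. A probed pair is unregistered and has no preimage of $T$ in $\Gamma_E$, since it lies in $\mathcal K_Q$ with positive probability. As $B_1$ and $B_4$ do not occur, any source of $T$ is private to $Q$ and is the only preimage. So the first replacement is correct. For the second, the owner of $(T,L_0)$ holds this same source, and $L_0\ne L$ both fit it. The third is correct by Lemma S5. Hence her final string $V$ equals Eve's final view $\widetilde V$ in the assisted execution.

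For part (b), each party runs its own side of the assisted execution together with Eve's rule. It obtains the other party's announcements as above. When the other party opens $T$ in Step 3, the required label-free descriptor $s$ is in $\Gamma_E$ or in the party's own table, and it calls $\mathsf{Dec}(s,T)$. Hence $V=V'=\widetilde V$ absent bad events.

In both cases the number of queries is $O(2^m+M_1+M_2+N)=O(n^8/\varepsilon^6)$.

### S3.5 Completing the proof

Let $\nu_A(\cdot\mid v)$ and $\nu_B(\cdot\mid v)$ be the laws of the outputs under $\mu_A$ and $\mu_B$ at the final view $v$. Choose them arbitrarily after an abort. We pass from the left side of (1) to the right side in three steps.

1. Replace the real triple by the assisted triple. By Lemmas S4 and S5 and Section S3.4, this costs at most $13\theta$.
2. Replace the outputs by independent draws from $\nu_A$ and $\nu_B$ given $\widetilde V$. Except with probability $13\theta$, the execution ends clean and without aborting. Lemma S3 then applies, so the cost is at most $13\theta+3\delta$.
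3. Replace $\widetilde V$ by $V$, at a cost of at most $13\theta$.

Since $3\delta\le\theta$, the total is at most $40\theta=\varepsilon$.

Every bound above holds for each fixing of $H$ on the inputs of length at most $m$. Since $m\ge\log_2n$, averaging gives the conditional statements.

For an efficient protocol, states and views have polynomial length. The weights in (S2) are obtained by replaying one party against the view. Hence $\mu$, Eve's next step, and the output laws can be computed in polynomial space, and the PSPACE oracle makes the algorithms efficient. ∎

## S4. Proofs of the separations

**Proof of Corollary 1.** Draw $Y_E$ from $\nu_A(\cdot\mid V)$. Applying this same sampling rule to $(V,Y_B)$ and to $(V,Y_B^*)$ shows that $(V,Y_E,Y_B)$ is within $\varepsilon$ of $(V,Y_A^*,Y_B^*)$. By (1), it is within $2\varepsilon$ of $(V,Y_A,Y_B)$. ∎

**Proof of Corollary 2.** Apply Theorem 2(b) with $Y_A=(x_0,x_1)$ and $Y_B=(c,y)$, where $y$ is Bob's output. Alice guesses the more likely value of $c$ under $\nu_B$. Bob draws $(c',y')$ from $\nu_B$ conditional on $c'=1-c$, and guesses $y'$. If this condition has probability zero, he guesses arbitrarily.

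First work under the law on the right side of (1), with both parties using $V$. Given $V$, let $p=\Pr(c=1)$ and $e_j=\Pr(y\ne x_j\mid c=j)$, setting $e_j=1$ when it is undefined. By conditional independence, Bob's guess is wrong with probability at most
$$pe_0+(1-p)e_1\le\{(1-p)e_0+pe_1\}+|2p-1|.$$
The term in braces is the conditional error of the protocol, so its mean is at most $\gamma+\varepsilon$. Alice's conditional advantage is $|2p-1|/2$, so $\mathbb E|2p-1|\le2\Delta_A+2\varepsilon$.

Returning to the real law and to Bob's string $V'$ costs at most $2\varepsilon$. Thus $1/2-\Delta_B\le\gamma+2\Delta_A+5\varepsilon$. ∎

**Proof of Theorem 3.** There are countably many efficient protocols, so it suffices to show that each is secure only on a null set of functions $H$. Fix one, with cost $n(\kappa)\ge\kappa$, and use the efficient attacks above with $\varepsilon=0.01$.

Suppose that it is a key agreement protocol on a set of positive measure. Then there are a set $\mathcal S$ of positive measure and a $\kappa_0$ such that, for all $H\in\mathcal S$ and $\kappa\ge\kappa_0$, the parties agree with probability at least $0.99$ and our eavesdropper succeeds with probability at most $0.51$.

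By Lévy's zero–one law, for some $\ell$ there is a fixing $\rho$ of $H$ on the inputs of length at most $\ell$ with $\Pr(\mathcal S\mid\rho)\ge0.99$. Given $\rho$, agreement has probability at least $0.98$ and the eavesdropper succeeds with probability at most $0.52$. For large $\kappa$, Corollary 1 holds given $\rho$, by the conditional form of Theorem 2. It gives success probability at least $0.96-o(1)$, a contradiction.

For oblivious transfer, the same argument gives a fixing $\rho$ under which $\gamma,\Delta_A,\Delta_B\le0.02$ for all large $\kappa$. Corollary 2 then gives $0.06\ge0.43-o(1)$, a contradiction. Combining these conclusions with Theorem 1 completes the proof. ∎
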